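\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

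\begin{document}

\title[Negative curvature without local immersions]{Hyperbolic Monge--Amp\`ere equations with H\"older data and negatively curved surfaces with no local $C^2$ isometric immersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the local isometric embedding problem for surfaces whose curvature is strictly negative and H\"older continuous. We prove that, among negatively curved metrics of class $C^{2,\alpha}$ for all $\alpha<1/3$, a generic one has no $C^2$ isometric immersion into $\RR^3$ on any open set. Likewise, for a generic negative function $f$ of class $C^\alpha$ for all $\alpha<1/2$, the equation $\det D^2u=f$ has no local classical solution. Both statements are false in the elliptic case. For the proofs we encode a solution by the occupation measures of two curves, and we bound the information which these measures can carry about random signs placed in the right-hand side. We close with some open problems.
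\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{local isometric embedding problem} asks whether a two-dimensional Riemannian metric $g$ is induced, near a given point, by a surface in Euclidean space. In coordinates, one looks for a map $r$ with values in $\RR^3$ such that
\begin{equation}\label{eq:isom}
\partial_i r\cdot\partial_j r=g_{ij},\qquad i,j=1,2.
\end{equation}
Solutions of class $C^1$ always exist, by the theorem of Nash and Kuiper \cite{Nash,Kuiper}. A solution of class $C^2$ has a second fundamental form $h$, which is tied to the curvature $K$ by the Gauss equation $\det h=K\det g$. This links \eqref{eq:isom} to the Monge--Amp\`ere equation
\begin{equation}\label{eq:MA}
\det D^2u=f,
\end{equation}
in which $f$ takes the place of the curvature.

For smooth metrics, the difficulty lies at the zeros of $K$. Local embeddings exist where $K\neq0$, and under various conditions on the way $K$ vanishes \cite{Lin85,Lin86,HanHong}. In the other direction, Pogorelov \cite{Pogorelov} found a $C^{2,1}$ metric with no $C^2$ embedding near one point, and his example was refined by Nadirashvili and Yuan \cite{NY}. Khuri \cite{Khuri} constructed smooth degenerate Monge--Amp\`ere equations without local $C^3$ solutions. Recent preprints give smooth metrics which near one point have no smooth immersion \cite{OpenAI}, or even no $C^2$ immersion \cite{SmoothC2}. In each of these examples the curvature, or the right-hand side, vanishes at the bad point.

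When $K$ does not vanish, the question is how much regularity $g$ must have. For $K>0$ the answer is the one suggested by Schauder theory. Alexandrov's realization theorem and the regularity theorem of Sabitov \cite{Sabitov} give a local $C^{2,\alpha}$ embedding of every $C^{2,\alpha}$ metric, $0<\alpha<1$. For $K<0$ the equations are hyperbolic. The classical theory, which goes back to Hartman and Wintner \cite{HW} (see also \cite{HanHong}), integrates a first derivative of $K$ along the characteristics, and so does not cover H\"older continuous curvature. To our knowledge it has remained undecided whether a negatively curved $C^{2,\alpha}$ metric must have a local $C^2$ embedding.

In this article we show that it need not. Let $\DD$ be the unit disc, and write $C^{k,\sigma-}=\bigcap_{\alpha<\sigma}C^{k,\alpha}(\overline\DD)$. Our first main result is the following; see Theorem \ref{thm:metric} for the full statement.

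\begin{thm}\label{thm:intro1}
There is a Riemannian metric $g\in C^{2,1/3-}$ with $K<0$ on $\overline\DD$ such that no nonempty open subset of $(\DD,g)$ has a $C^2$ isometric immersion into $\RR^3$. Such metrics are residual among the negatively curved metrics of this class.
\end{thm}

In particular, there are such metrics arbitrarily close to a hyperbolic one. For equation \eqref{eq:MA} we reach a higher exponent, see Theorem \ref{thm:MA}.

\begin{thm}\label{thm:intro2}
For a residual set of negative functions $f\in C^{0,1/2-}$, equation \eqref{eq:MA} has no $C^2$ solution on any nonempty open subset of $\DD$.
\end{thm}

Let us explain the approach. On a small set, and after a linear change of variables, a $C^2$ solution has the form $u=xy+v$ with $D^2v$ small. We have
\begin{equation}\label{eq:N}
\det D^2u=-1-2\cN(v),\qquad \cN(v):=v_{xy}-\tfrac12\det D^2v .
\end{equation}
After rescaling we therefore consider $\cN(v)=aG$ on a square of side comparable to $L=a^{-2}$, where $G$ is a sum of $L^2$ unit bumps with random signs. For the linear equation $v_{xy}=aG$, the derivative $v_{xx}$ performs a random walk along vertical lines. It makes $L$ steps of size $a$, so it cannot stay small.

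For the nonlinear equation this reasoning fails, because the characteristics depend on the solution. No Cauchy data are prescribed, so the solution may use all the signs to decide which bumps each characteristic meets, and where. It has about $L$ degrees of freedom with which to meet about $L$ constraints. A bound on its ability to steer must therefore be correct up to a constant factor, and a logarithmic loss would be too much.

We obtain such a bound as follows. A solution of $\cN(v)=0$ is described by two curves. When $G\neq0$ these curves move, and the effect of a bump on them is a bilinear function of their occupation measures. Local Fourier coefficients of these measures then satisfy a recursion
\begin{equation}\label{eq:rec-intro}
Z_{t+1}=Z_t+aB_t\gamma_t+a^2R_t,
\end{equation}
where $\gamma_t$ is the $t$-th row of signs. The states $Z_t$ may depend on future rows. We observe $Z_t$ through Gaussian noise and prove that, summed over $t$, the observations carry only $O(L)$ units of information about the next row. This is too little to cancel the quadratic variation of \eqref{eq:rec-intro}.

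\begin{rem}
If $f$ is merely continuous, nonexistence for \eqref{eq:MA} follows from the theorems of Burago and Kleiner \cite{BK} and McMullen \cite{McMullen}, since $Du$ would be locally bi-Lipschitz with Jacobian $f$. That obstruction disappears for H\"older data, where the Jacobian equation is solvable \cite{DM}. We do share with those papers the plan of first excluding solutions on one square and then planting small copies of that square.
\end{rem}

\begin{rem}
Several of our tools are known. The linearization of $\det D^2u=-1$ by a contact transformation is classical. An integral over the sum of two curves depends only on their occupation measures \cite{GH}; this was used for Goursat problems by Bechtold, Harang and Rana \cite[Section 4.2]{BHR}, and Lemma \ref{lem:holder} rests on the same fact. Our Gaussian observations are those of stochastic localization, in the form given in \cite{EM}, and we use the identity of Guo, Shamai and Verd\'u \cite{GSV}. Chaining with mutual information is due to Asadi, Abbe and Verd\'u \cite{AAV}. Comparing the information needed for stabilization with the growth of uncertainty is the idea behind the data rate theorems of control theory \cite{TM}.
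\end{rem}

The article has six sections. Notation is fixed in Section \ref{sec:notation}. Section \ref{sec:rec} treats recursions of the form \eqref{eq:rec-intro} and involves no differential equations. In Section \ref{sec:square} we apply it to the equation $\cN(v)=aG$. Theorems \ref{thm:intro1} and \ref{thm:intro2} are proved in Section \ref{sec:geometry}, and Section \ref{sec:open} lists what remains open.

\section{Notation}\label{sec:notation}

We write $A\lesssim B$ if $A\le CB$. At the start of each section we say what $C$ may depend on. For a $2\times2$ matrix, $|\cdot|$ is the largest absolute value of an entry, and
\[
H_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}
\]
is the Hessian of $xy$. The spaces $C^{k,\sigma-}$ carry the Fr\'echet topology given by the $C^{k,\alpha}$ norms, $\alpha<\sigma$. Smooth functions are dense in them, by mollification and interpolation.

Throughout, $L$ is a large integer and
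\[
a=L^{-1/2}.
\]
The array $\gamma=(\gamma_0,\dots,\gamma_{L-1})$ consists of $L$ rows $\gamma_t=(\gamma_{t,c})_{0\le c<L}\in\{\pm1\}^L$, and has the uniform distribution. We set $\cF_t=\sigma(\gamma_0,\dots,\gamma_{t-1})$. Mutual information is denoted by $I$ and uses natural logarithms.

\begin{defn}
Let $\cJ$ be a finite set, whose elements we call sites, and let $\sH=(\ell^2)^{\cJ}$. This is a real Hilbert space with norm $|\cdot|$ and inner product $(\cdot,\cdot)$. For $w=(w_j)_{j\in\cJ}\in\sH$ we set
\[
\|w\|_r=\Big(\frac1L\sum_{j\in\cJ}|w_j|^r\Big)^{1/r},\qquad \langle w,w'\rangle=\frac1L(w,w').
\]
The same notation is used on $\RR^L$. For a linear map $B:\RR^L\to\sH$ we define
\[
\|B\|_*=\max_{\sigma\in\{\pm1\}^L}\|B\sigma\|_2+\sup_{\|w\|_4\le1}\|B^*w\|_2 .
\]
\end{defn}

We always have $|\cJ|\lesssim L$, and hence $\|w\|_2\lesssim\|w\|_4$.

\section{Random recursions with anticipating coefficients}\label{sec:rec}

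We first collect two facts about Gaussian observations. We then bound the information in a recursion of the form \eqref{eq:rec-intro}, and deduce that its solutions cannot be confined. Implicit constants in this section depend only on the number $C_0$ in Definition \ref{def:rec}.

\subsection{Gaussian observations}

Let $Z$ be an $\sH$-valued random variable with finitely many values. Let $(W_\omega)_{\omega\ge0}$ have standard Brownian motions as its coordinates, independent of each other and of everything else. The observation of $Z$ at precision $\omega$ is
\[
Y^\omega=\omega Z+W_\omega .
\]
Only the projection of $Y^\omega$ onto the span of the values of $Z$ is informative, so the computations below are finite-dimensional. Given $Y^\omega$, the earlier path $(Y^{\omega'})_{\omega'\le\omega}$ is a Brownian bridge independent of $Z$, and it adds no information. By a \emph{replica} we mean a copy of the unobserved variables which is conditionally independent of them given the observations, with the same conditional law. Replicas are marked by a tilde.

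\begin{lem}[\cite{GSV}]\label{lem:immse}
The function $\omega\mapsto I(Z;Y^\omega)$ vanishes at $0$, is continuously differentiable, and satisfies
\[
\frac{\dd}{\dd\omega}I(Z;Y^\omega)=\frac12\,\EE\big|Z-\EE[Z\,|\,Y^\omega]\big|^2 .
\]
\end{lem}

In particular $I(Z;Y^\omega)\le\frac\omega2\EE|Z-z|^2$ for any fixed $z$. The next lemma controls the change of information under a perturbation. Its proof uses the symmetry between a signal and its replica in the usual way, compare \cite{LM}.

\begin{lem}\label{lem:perturb}
Let $(Z,V)$ take finitely many values in $\sH\times\sH$, and let $\hat Z,\hat V$ be the conditional means given $Y^\omega=\omega Z+W_\omega$. Then
\[
I\big(Z+V;\,\omega(Z+V)+W_\omega\big)\le I(Z;Y^\omega)+\omega\,\EE(Z-\hat Z,V)+\omega\,\EE|V-\hat V|^2 .
\]
\end{lem}

\begin{proof}
Let $\EE'$ denote averaging over an independent copy $(Z',V')$. By Bayes' formula,
\[
I(Z;Y^\omega)=-\EE\log\EE'\exp\Big(-\frac\omega2|Z-Z'|^2-(W_\omega,Z-Z')\Big).
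\]
Moreover, the law of $(Z',V')$ tilted by this exponential is the conditional law of $(Z,V)$ given $Y^\omega$. Subtract this formula from the one for $Z+V$, and apply Jensen's inequality under the tilted law. The difference of the two informations is at most
\[
\omega\,\EE(Z-\tilde Z,V-\tilde V)+\frac\omega2\,\EE|V-\tilde V|^2+\EE(W_\omega,V-\tilde V).
\]
The first two terms equal $2\omega\,\EE(Z-\hat Z,V)$ and $\omega\,\EE|V-\hat V|^2$. Next, $\EE(W_\omega,V)=0$. Since $(\tilde Z,\tilde V,Y^\omega)$ has the law of $(Z,V,Y^\omega)$, we also have $\EE(Y^\omega-\omega\tilde Z,\tilde V)=0$. The third term is therefore
\[
-\EE(W_\omega,\tilde V)=\omega\,\EE(Z-\tilde Z,\tilde V)=-\omega\,\EE(Z-\hat Z,V).\qedhere
\]
\end{proof}

\subsection{A bound on the information about the next row}

\begin{defn}\label{def:rec}
Let $|\cJ|\le C_0L$. Suppose that $Z_t,R_t\in\sH$ and linear maps $B_t:\RR^L\to\sH$ are functions of the \emph{whole} array $\gamma$, and that
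\begin{equation}\label{eq:rec}
Z_{t+1}=Z_t+aB_t\gamma_t+a^2R_t,\qquad 0\le t<L .
\end{equation}
We call the recursion \emph{$C_0$-regular} if the following conditions hold for all $t$ and $\gamma$.
\begin{enumerate}
\item[(A1)] $\|R_t\|_2\le C_0$, and $\|B_tx\|_2\le C_0\|x\|_2$ for all $x\in\RR^L$.
\item[(A2)] For every other array $\tilde\gamma$,
\[
\|B_t(\gamma)-B_t(\tilde\gamma)\|_*\le C_0\|Z_t(\gamma)-Z_t(\tilde\gamma)\|_4^{9/10}.
\]
\item[(A3)] For every $j\in\cJ$ and $m\ge2$, the sequence obtained from $Z_{t,j}\in\ell^2$ by deleting its first $m$ entries has norm at most $C_0m^{-49}$.
\item[(A4)] There is a function $U(\gamma)\in\sH$ with at most $e^{C_0L}$ values such that $\|Z_0-U\|_2\le C_0$.
\end{enumerate}
\end{defn}

Fix a $C_0$-regular recursion, and define
\[
Y_t^\omega=\omega Z_t+W_\omega,\qquad \cG_t^\omega=\cF_t\vee\sigma(Y_t^{\omega'}:\omega'\le\omega),\qquad \rho(\omega)=\omega^{-7/16}.
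\]
The quantities to be estimated are
\[
I_t(\omega)=\frac1L\,I(\gamma_t;Y_t^\omega\,|\,\cF_t),\qquad \cI(\omega)=\sum_{t=0}^{L-1}I_t(\omega).
\]
We first note that the observations determine the state and the coefficient with good accuracy.

\begin{lem}\label{lem:est}
Let $\omega\ge1$, and let $(\tilde Z_t,\tilde B_t)$ be a replica given $\cG_t^\omega$. Then
\[
\big(\EE\|Z_t-\tilde Z_t\|_4^4\big)^{1/4}+\big(\EE\|B_t-\tilde B_t\|_*^4\big)^{1/4}\lesssim\rho(\omega).
\]
The same bound holds with the conditional means given $\cG_t^\omega$ in place of the replica.
\end{lem}

\begin{proof}
Let $\bar Z$ be obtained from $\omega^{-1}Y_t^\omega$ by keeping the first $m=\lceil2\omega^{1/99}\rceil$ entries at every site and setting the others to zero. By (A3),
\[
\EE\|Z_t-\bar Z\|_4^4\lesssim(m/\omega)^2+m^{-196}\lesssim\omega^{-196/99}.
\]
The pairs $(\tilde Z_t,\bar Z)$ and $(Z_t,\bar Z)$ have the same law, so $(\EE\|Z_t-\tilde Z_t\|_4^4)^{1/4}\lesssim\omega^{-49/99}$. Now use (A2) and the inequality $\frac9{10}\cdot\frac{49}{99}>\frac7{16}$. The last assertion follows from Jensen's inequality.
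\end{proof}

The next lemma bounds the correlation of a random vector with the row $\gamma_t$.

\begin{lem}\label{lem:chain}
Let $\theta_k\in\RR^L$ be $\cG_t^{2^k\omega}$-measurable for $k\ge0$, let $\theta_{-1}=0$, and suppose that $\theta_k\to\theta$ in mean square. Then
\[
|\EE\langle\theta,\gamma_t\rangle|\le\sum_{k\ge0}\big(\EE\|\theta_k-\theta_{k-1}\|_2^2\big)^{1/2}\sqrt{2I_t(2^k\omega)} .
\]
\end{lem}

\begin{proof}
For the uniform law on $\{\pm1\}^L$ we have $\log\EE e^{x\cdot\gamma_t}\le|x|^2/2$. By the variational formula for relative entropy, a law on $\{\pm1\}^L$ with mean $x$ therefore has relative entropy at least $|x|^2/2$ with respect to the uniform law. As $\gamma_t$ is independent of $\cF_t$, this gives
\[
\EE\big\|\EE[\gamma_t\,|\,\cG_t^{\omega}]\big\|_2^2\le2I_t(\omega)
\]
for every $\omega$. Write $\theta=\sum_k(\theta_k-\theta_{k-1})$, condition the $k$-th term on $\cG_t^{2^k\omega}$, and apply the Cauchy--Schwarz inequality.
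\end{proof}

We can now prove the central estimate. The trivial bound for its left-hand side is $L\log2$.

\begin{prop}\label{prop:info}
For every $\omega\ge1$ we have $\cI(\omega)\lesssim\omega^{3/4}$.
\end{prop}

\begin{proof}
Fix $\omega\ge1$ and write $\rho=\rho(\omega)$. A hat denotes the conditional mean given $\cG_t^\omega$, and a check denotes the conditional mean given $\cG_t^\omega\vee\sigma(\gamma_t)$. Put $\mathfrak h_t(\omega)=L^{-1}I(Z_t;Y_t^\omega\,|\,\cF_t)$. Given $Z_t$, the observation $Y_t^\omega$ is independent of $\gamma$. The chain rule therefore yields
\begin{equation}\label{eq:chainrule}
\frac1L\,I(Z_t;Y_t^\omega\,|\,\cF_{t+1})=\mathfrak h_t(\omega)-I_t(\omega).
\end{equation}
We differentiate \eqref{eq:chainrule} by Lemma \ref{lem:immse} and obtain
\begin{equation}\label{eq:Iprime}
2I_t'(\omega)=\EE\|Z_t-\hat Z_t\|_2^2-\EE\|Z_t-\check Z_t\|_2^2=\EE\|\check Z_t-\hat Z_t\|_2^2 .
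\end{equation}
In particular $\cI$ is nondecreasing.

For the initial state, (A4) gives $I(Z_0;Y_0^1)\le C_0L+I(Z_0;Y_0^1\,|\,U)\lesssim L$. Lemmas \ref{lem:immse} and \ref{lem:est} give $\mathfrak h_0'(\omega)\lesssim\rho(\omega)^2$. Hence
\begin{equation}\label{eq:h0}
\mathfrak h_0(\omega)\lesssim\omega^{1/8}.
\end{equation}

Now apply Lemma \ref{lem:perturb}, conditionally on $\cF_{t+1}$, to $Z_t$ and $V=aB_t\gamma_t+a^2R_t$. In view of \eqref{eq:chainrule}, it reads
\begin{equation}\label{eq:step}
I_t\le\mathfrak h_t-\mathfrak h_{t+1}+\omega\,\EE\langle Z_t-\check Z_t,V\rangle+\omega\,\EE\|V-\check V\|_2^2 .
\end{equation}
The vector $\hat B_t\gamma_t$ is measurable with respect to $\cG_t^\omega\vee\sigma(\gamma_t)$. So (A1) and Lemma \ref{lem:est} imply
\begin{equation}\label{eq:easy}
\EE\|V-\check V\|_2^2\le\EE\|V-a\hat B_t\gamma_t\|_2^2\lesssim a^2\rho^2+a^4,\qquad
|\EE\langle Z_t-\check Z_t,a^2R_t\rangle|\lesssim a^2\rho .
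\end{equation}
By the same measurability, $\hat B_t\gamma_t$ is orthogonal to $Z_t-\check Z_t$. Consequently
\begin{equation}\label{eq:split}
\EE\langle Z_t-\check Z_t,B_t\gamma_t\rangle=\EE\langle\theta,\gamma_t\rangle-\EE\langle\check Z_t-\hat Z_t,(B_t-\hat B_t)\gamma_t\rangle,
\end{equation}
where $\theta=(B_t-\hat B_t)^*(Z_t-\hat Z_t)$. By \eqref{eq:Iprime} and Lemma \ref{lem:est}, the last term in \eqref{eq:split} is at most a constant times $\rho\sqrt{I_t'(\omega)}$ in absolute value.

To treat $\theta$, let $Z^{(k)}$ and $B^{(k)}$ be the conditional means of $Z_t$ and $B_t$ given $\cG_t^{2^k\omega}$. Set $\theta_k=(B^{(k)}-\hat B_t)^*(Z^{(k)}-\hat Z_t)$. Then $\theta_0=0$ and
\[
\theta-\theta_k=(B_t-B^{(k)})^*(Z_t-\hat Z_t)+(B^{(k)}-\hat B_t)^*(Z_t-Z^{(k)}).
\]
The definition of $\|\cdot\|_*$, H\"older's inequality and Lemma \ref{lem:est} show that $(\EE\|\theta-\theta_k\|_2^2)^{1/2}\lesssim\rho\,\rho(2^k\omega)$. Lemma \ref{lem:chain} then gives
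\begin{equation}\label{eq:theta}
|\EE\langle\theta,\gamma_t\rangle|\lesssim\rho\sum_{k\ge1}\rho(2^k\omega)\sqrt{I_t(2^k\omega)} .
\end{equation}

We insert \eqref{eq:easy}, \eqref{eq:split} and \eqref{eq:theta} in \eqref{eq:step} and sum over $t$. Since $a^2L=1$, we have $a\sum_t\sqrt{x_t}\le(\sum_tx_t)^{1/2}$ for nonnegative $x_t$. Using also \eqref{eq:h0} and $\mathfrak h_L\ge0$, we arrive at
\begin{equation}\label{eq:selfcons}
\cI(\omega)\lesssim\omega^{9/16}+\frac\omega L+\omega^{9/16}\sqrt{\cI'(\omega)}+\omega^{9/16}\sum_{k\ge1}\rho(2^k\omega)\sqrt{\cI(2^k\omega)} .
\end{equation}

Let $M=\sup_{\omega\ge1}\omega^{-3/4}\cI(\omega)$, which is finite because $\cI\le L$. If $\omega_0\ge L^{4/3}$, then $\cI(\omega_0)\le\omega_0^{3/4}$. If $1\le\omega_0\le L^{4/3}$, the mean value theorem provides $\omega\in[\omega_0,2\omega_0]$ with
\[
\cI'(\omega)\le\cI(2\omega_0)/\omega_0\lesssim M\omega^{-1/4}.
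\]
At this point $\omega/L\lesssim\omega^{1/4}$. Since $\frac38<\frac7{16}$, the series in \eqref{eq:selfcons} is bounded by a constant times $\sqrt M\,\omega^{-1/16}$. Thus
\[
\cI(\omega_0)\le\cI(\omega)\lesssim\omega^{9/16}+\sqrt M\big(\omega^{7/16}+\omega^{1/2}\big)\lesssim(1+\sqrt M)\,\omega_0^{3/4}.
\]
We conclude that $M\lesssim1+\sqrt M$, and so $M\lesssim1$.
\end{proof}

\subsection{Impossibility of confinement}

The following theorem is the only result of this section which is needed later.

\begin{thm}\label{thm:confine}
For every $C_0\ge1$ there are $\delta_0>0$ and $L_0$ with the following property. Consider a $C_0$-regular recursion with $L\ge L_0$. Let $\Lambda:\sH\to\sH$ be a linear map such that
\begin{enumerate}
\item[(A5)] $\Lambda$ and $\Lambda^*$ have operator norm at most $C_0$ for both $\|\cdot\|_2$ and $\|\cdot\|_4$, and $\|\Lambda B_t\gamma_t\|_2\ge1/C_0$ for all $t$ and $\gamma$.
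\end{enumerate}
Then $\|\Lambda Z_t(\gamma)\|_4>\delta_0$ for some $\gamma$ and some $0\le t\le L$.
\end{thm}

\begin{proof}
Suppose that $\|\Lambda Z_t\|_4\le\delta\le1$ for all $t$ and $\gamma$. Put $\theta^t=B_t^*\Lambda^*\Lambda Z_t$. By \eqref{eq:rec},
\[
\|\Lambda Z_{t+1}\|_2^2-\|\Lambda Z_t\|_2^2=2a\langle\theta^t,\gamma_t\rangle+2a^2\langle\Lambda Z_t,\Lambda R_t\rangle+\|a\Lambda B_t\gamma_t+a^2\Lambda R_t\|_2^2 .
\]
The last term is at least $a^2/(2C_0^2)-C_0^4a^4$. Taking expectations and summing over $t$, we find
\begin{equation}\label{eq:energy}
1\lesssim\delta+\frac1L+a\sum_t|\EE\langle\theta^t,\gamma_t\rangle| .
\end{equation}
We have $\|\theta^t\|_2\lesssim\delta$. For a replica given $\cG_t^{2^k}$,
\[
\theta^t-\tilde\theta^t=(B_t-\tilde B_t)^*\Lambda^*\Lambda Z_t+\tilde B_t^*\Lambda^*\Lambda(Z_t-\tilde Z_t).
\]
Let $\theta^t_k=\EE[\theta^t\,|\,\cG_t^{2^k}]$ and $\theta^t_{-1}=0$. Lemma \ref{lem:est} shows that $\theta_k^t\to\theta^t$ in mean square, and that
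\[
\big(\EE\|\theta^t_k-\theta^t_{k-1}\|_2^2\big)^{1/2}\lesssim\min(\delta,2^{-7k/16})\le\delta^{1/14}2^{-13k/32}.
\]
By Lemma \ref{lem:chain} and Proposition \ref{prop:info},
\[
a\sum_t|\EE\langle\theta^t,\gamma_t\rangle|\lesssim\delta^{1/14}\sum_{k\ge0}2^{-13k/32}\sqrt{\cI(2^k)}\lesssim\delta^{1/14}\sum_{k\ge0}2^{-k/32}.
\]
Hence \eqref{eq:energy} gives $1\lesssim\delta^{1/14}+1/L$. This is false if $\delta$ is small and $L$ is large.
\end{proof}

\section{The hyperbolic Monge--Amp\`ere equation on a large square}\label{sec:square}

Fix a smooth function $\phi\ge0$ on $\RR^2$, supported in the unit disc, with integral one. Define
\[
X_{t,c}=\big(100c,\ 100(t-c)+50\big),\qquad G_\gamma=\sum_{0\le t,c<L}\gamma_{t,c}\,\phi(\cdot-X_{t,c}).
\]
The bumps of row $t$ lie in the strip $S_t=\{100t\le x+y\le100(t+1)\}$. All bumps have disjoint supports in $[-101L,101L]^2$, so $G_\gamma$ is bounded in $C^1$ uniformly in $L$ and $\gamma$. Let $\mathsf S_L=[-1000L,1000L]^2$, and recall the operator $\cN$ from \eqref{eq:N}. The aim of this section is the following theorem.

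\begin{thm}\label{thm:square}
There are $\eps\in(0,10^{-3})$ and $L_0$ with the following property. For every $L\ge L_0$ there is an array $\gamma$ such that no $v\in C^2(\mathsf S_L)$ satisfies
\begin{equation}\label{eq:model}
|D^2v|\le\eps\quad\text{and}\quad|\cN(v)-aG_\gamma|\le a^2\qquad\text{on }\mathsf S_L .
\end{equation}
\end{thm}

We argue by contradiction. Let $\eps<10^{-3}$, and suppose that for each $\gamma$ we have chosen a solution $v$ of \eqref{eq:model}. Subtracting a linear function, we may assume that $Dv(0)=0$. From these solutions we shall build a regular recursion. Implicit constants in this section depend only on fixed cutoff functions, and not on $\eps$, $L$ or $\gamma$.

\subsection{Two curves and their occupation measures}

Set
\[
p=v_x,\qquad q=v_y,\qquad\xi=x+\tfrac12q,\qquad\eta=y+\tfrac12p,\qquad s=x+y .
\]
Then $|p|,|q|\le2L$. A direct computation gives
\begin{equation}\label{eq:forms}
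\dd\xi\wedge\dd p=\dd q\wedge\dd\eta=\cN(v)\dd x\wedge\dd y .
\end{equation}
Along a line $s=\mathrm{const}$ we have $|\dd\xi/\dd x-1|\le\eps$ and $|\dd p/\dd x|\le2\eps$. Hence $(\xi,s)$ are $C^1$ coordinates, with Jacobian in $[1-\eps,1+\eps]$. By symmetry, so are $(s,\eta)$. We may thus write
\[
p=P_s(\xi),\qquad q=Q_s(\eta),\qquad|P_s'|,|Q_s'|\le3\eps .
\]
For $0\le s\le100L$ these functions are defined at least on $[-800L,800L]$. We extend them from this interval to $C^1$ functions on $\RR$ with the same bound on the slope.

By \eqref{eq:forms} we have $\partial_sP_s(\xi)\dd\xi\dd s=\cN(v)\dd x\dd y$, and likewise for $Q$. In particular
\begin{equation}\label{eq:slow}
|\partial_sP_s|+|\partial_sQ_s|\lesssim a\qquad\text{on }[-800L,800L].
\end{equation}
For a function $P$, let $\mathfrak m_P(F)=\int F(\xi,P(\xi))\dd\xi$ be the occupation measure of its graph. If $F$ is smooth and vanishes for $|\xi|\ge800L$, the same change of variables gives
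\begin{equation}\label{eq:balance}
\mathfrak m_{P_{100(t+1)}}(F)-\mathfrak m_{P_{100t}}(F)=\int_{S_t\cap\mathsf S_L}\partial_pF(\xi,p)\,\cN(v)\dd x\dd y .
\end{equation}
The same identity holds for $Q$, with $(\eta,q)$ in place of $(\xi,p)$.

We record these measures through their local Fourier coefficients. Let $\chi\ge0$ be smooth and supported in $[-1,1]$, with $\sum_{j\in\ZZ}\chi(\cdot-j)=1$. Write $\langle n\rangle=(1+|n|^2)^{1/2}$.

\begin{defn}\label{def:state}
Let $\cJ=\ZZ\cap[-400L,400L]$. For $j\in\cJ$ and $n\in\ZZ^2$, set
\[
F_{j,*}(\xi,p)=\chi(\xi-j)\,p,\qquad F_{j,n}(\xi,p)=\langle n\rangle^{-100}\chi(\xi-j)\,e^{i(n_1\xi+n_2p)} .
\]
Let $z_{j,n}(P)=\mathfrak m_P(F_{j,n})$ for $n\in\ZZ^2\cup\{*\}$, and let $z_j(P)=(z_{j,n}(P))_n$. The \emph{state} $Z_t\in\sH$ is given by
\[
Z_{t,j}=\big(z_j(P_{100t}),\,z_j(Q_{100t})\big).
\]
We regard $Z_{t,j}$ as a real sequence. Its first two entries are $z_{j,*}(P_{100t})$ and $z_{j,*}(Q_{100t})$. The real and imaginary parts of the other entries follow in order of increasing $|n|$.
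\end{defn}

We use the convention $\langle*\rangle=1$. Note that $z_{j,*}(P)$ is an average of $P$ over $[j-1,j+1]$. The next lemma says that the coefficients control all smooth integrals along the graph, with little loss.

\begin{lem}\label{lem:curve}
Let $P,\tilde P$ be $C^1$ functions with slopes at most $3\eps$, and let $|\xi_0|\le200L$. Suppose that
\[
\mathsf d:=\sum_{|j-\xi_0|\le10}|z_j(P)-z_j(\tilde P)|\le\frac1{10}.
\]
Then $|P-\tilde P|\le1/5$ on $[\xi_0-9,\xi_0+9]$. Moreover, if $H(\xi,p)$ is smooth and vanishes for $|\xi-\xi_0|\ge4$, then
\[
|\mathfrak m_P(H)-\mathfrak m_{\tilde P}(H)|+\Big|\int\big(H(\xi,P)P'-H(\xi,\tilde P)\tilde P'\big)\dd\xi\Big|\lesssim\|H\|_{C^{96}}\,\mathsf d^{9/10}.
\]
\end{lem}

\begin{proof}
The first assertion follows from the bound on $z_{j,*}(P)-z_{j,*}(\tilde P)$ and the bound on the slopes. Let $p_0=P(\xi_0)$ and $|j-\xi_0|\le5$. Over $[j-1,j+1]$, both graphs lie in the square of side $2$ centred at $(j,p_0)$. On this square, $H$ agrees with a function which is $2\pi$-periodic in each variable and has Fourier coefficients bounded by a constant times $\langle n\rangle^{-95}\|H\|_{C^{95}}$. Only the norm of $H$ on $\{|p-p_0|\le2\}$ enters here. Therefore
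\begin{align*}
\big|(\mathfrak m_P-\mathfrak m_{\tilde P})\big(\chi(\xi-j)H\big)\big|
&\lesssim\|H\|_{C^{95}}\sum_{n\in\ZZ^2}\langle n\rangle^{-95}\min\big(2,\langle n\rangle^{100}\mathsf d\big)\\
&\lesssim\|H\|_{C^{95}}\,\mathsf d^{9/10}\sum_{n\in\ZZ^2}\langle n\rangle^{-5}.
\end{align*}
Summing over $j$ bounds the first difference. For the second, let $H_1(\xi,p)=\int_{p_0}^pH(\xi,p')\dd p'$. Then $\int H(\xi,P)P'\dd\xi=-\mathfrak m_P(\partial_\xi H_1)$, and similarly for $\tilde P$. It remains to apply the first bound to $\partial_\xi H_1$.
\end{proof}

\subsection{The effect of one row of bumps}

Fix $t$ and abbreviate $P=P_{100t}$, $Q=Q_{100t}$ and $X_c=X_{t,c}$. Define
\[
\Theta(\xi,\eta)=\big(\xi-\tfrac12Q(\eta),\ \eta-\tfrac12P(\xi)\big).
\]
The map $\Theta-\mathrm{id}$ is $\frac32\eps$-Lipschitz. Hence $\Theta$ is a $C^1$ diffeomorphism of $\RR^2$, with Jacobian $1-\frac14P'Q'$, and $\Theta^{-1}-\mathrm{id}$ is $2\eps$-Lipschitz. Write $(\xi^0,\eta^0)=\Theta^{-1}$ and $(\xi_c,\eta_c)=\Theta^{-1}(X_c)$.

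At a point $X=(x,y)\in S_t\cap\operatorname{supp}G_\gamma$ we have $X=(\xi-\frac12Q_s(\eta),\eta-\frac12P_s(\xi))$. So \eqref{eq:slow} implies
\begin{equation}\label{eq:frozen}
|\xi-\xi^0|+|\eta-\eta^0|+|p-P(\xi^0)|+|q-Q(\eta^0)|\lesssim a .
\end{equation}
For large $L$ it follows that $|\xi_c|,|\eta_c|\le103L$. We also have
\begin{equation}\label{eq:separated}
\xi_{c+1}-\xi_c\ge90,\qquad\eta_c-\eta_{c+1}\ge90 .
\end{equation}

Let $b_c\in\sH$ be the vector whose entry corresponding to $z_{j,n}(P)$ is
\begin{equation}\label{eq:column}
\int\partial_pF_{j,n}\big(\xi^0(X),P(\xi^0(X))\big)\,\phi(X-X_c)\dd X .
\end{equation}
The entries corresponding to $z_{j,n}(Q)$ are given by the same formula with $(\eta^0,Q(\eta^0))$. Define $B_tx=\sum_cx_cb_c$.

\begin{lem}\label{lem:recursion}
The states $Z_t$ satisfy \eqref{eq:rec}. Conditions (A1), (A3) and (A4) hold with an absolute constant.
\end{lem}

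\begin{proof}
Apply \eqref{eq:balance} to $F_{j,n}$. The part of $S_t\cap\mathsf S_L$ on which $|\xi-j|\le2$ has bounded area. By \eqref{eq:model}, replacing $\cN(v)$ by $aG_\gamma$ costs $O(a^2\langle n\rangle^{-99})$. By \eqref{eq:frozen}, then replacing $(\xi,p)$ by $(\xi^0,P(\xi^0))$ costs $O(a^2\langle n\rangle^{-98})$. The entries for $Q$ are treated in the same way. This proves \eqref{eq:rec}, with $|R_{t,j}|\lesssim1$ for every $j$.

We have $|b_c|\lesssim1$, and $b_c$ is supported on sites within distance $3$ of $\xi_c$ or $\eta_c$. By \eqref{eq:separated}, each site lies in the support of at most two vectors $b_c$. This gives (A1). Condition (A3) follows from $|z_{j,n}|\le\langle n\rangle^{-100}$ for $n\in\ZZ^2$.

For (A4), let $U_j$ consist of the integer parts of the first two entries of $Z_{0,j}$, followed by zeros. Then $|Z_{0,j}-U_j|\lesssim1$. These integers are $O(L)$, and they change by at most one from a site to the next. So $U$ takes at most $e^{CL}$ values.
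\end{proof}

It remains to compare the coefficients which come from two different solutions.

\begin{lem}\label{lem:holder}
Condition (A2) holds with an absolute constant.
\end{lem}

\begin{proof}
Mark by a tilde the objects which belong to a second array. Let $\mathsf d_c$ be the sum of $|Z_{t,j}-\tilde Z_{t,j}|$ over the sites within distance $10$ of $\xi_c$ or $\eta_c$. We claim that
\begin{equation}\label{eq:bc}
|b_c-\tilde b_c|\lesssim\mathsf d_c^{9/10}.
\end{equation}
This is clear if $\mathsf d_c>1/10$. Otherwise the first part of Lemma \ref{lem:curve} gives $|\tilde\Theta(\xi_c,\eta_c)-X_c|\le1/5$. Hence $\phi(\Theta-X_c)$ and $\phi(\tilde\Theta-X_c)$ are both supported within distance $2$ of $(\xi_c,\eta_c)$.

Let $\beta$ be a smooth function equal to one on $[-2,2]$ and supported in $(-4,4)$. Put
\[
H(\xi,p,\eta,q)=\beta(\xi-\xi_c)\beta(\eta-\eta_c)\,\partial_pF_{j,n}(\xi,p)\,\phi\big((\xi-\tfrac12q,\eta-\tfrac12p)-X_c\big).
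\]
Then $\|H\|_{C^{96}}\lesssim\langle n\rangle^{-3}$. After the substitution $X=\Theta(\xi,\eta)$, the entry \eqref{eq:column} becomes
\[
\iint H\big(\xi,P(\xi),\eta,Q(\eta)\big)\Big(1-\tfrac14P'(\xi)Q'(\eta)\Big)\dd\xi\dd\eta .
\]
The corresponding entry of $\tilde b_c$ is the same integral, with the same $H$, for $\tilde P$ and $\tilde Q$. We first replace $P$ by $\tilde P$, using Lemma \ref{lem:curve} for each fixed $\eta$. We then replace $Q$ by $\tilde Q$, using it for each fixed $\xi$. The two entries thus differ by at most a constant times $\langle n\rangle^{-3}\mathsf d_c^{9/10}$. The entries for $Q$ are symmetric. Only boundedly many sites contribute, and $\langle n\rangle^{-3}$ is square summable, so \eqref{eq:bc} follows.

By \eqref{eq:separated}, each site enters at most two of the sums $\mathsf d_c$. Together with H\"older's inequality, this shows that
\[
\Gamma:=\Big(\frac1L\sum_c|b_c-\tilde b_c|^4\Big)^{1/4}\lesssim\|Z_t-\tilde Z_t\|_4^{9/10}.
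\]
Each vector $b_c-\tilde b_c$ is supported on at most $28$ sites, and each site lies in at most four of these supports. For $\sigma\in\{\pm1\}^L$ and $w\in\sH$ we therefore have
\begin{align*}
\|(B_t-\tilde B_t)\sigma\|_2^2&\le\frac4L\sum_c|b_c-\tilde b_c|^2\le4\Gamma^2,\\
\|(B_t-\tilde B_t)^*w\|_2^2&\le\frac1L\sum_c|b_c-\tilde b_c|^2\sum_{j\in\operatorname{supp}(b_c-\tilde b_c)}|w_j|^2\lesssim\Gamma^2\|w\|_4^2 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
Define $\Lambda$ as follows. The first entry of $(\Lambda w)_j$ is the first entry of $w_{j+1}-w_j$, and all its other entries vanish. At the last site we set $(\Lambda w)_j=0$. Both $\Lambda$ and $\Lambda^*$ have norm at most $2$ for $\|\cdot\|_2$ and $\|\cdot\|_4$.

The first entries of $b_c$ are the numbers $\int\chi(\xi^0(X)-j)\phi(X-X_c)\dd X$. They are nonnegative, they sum to one, and they vanish outside seven consecutive sites. So two neighbouring ones differ by at least $1/49$, and $|\Lambda b_c|\ge1/49$. The vectors $\Lambda b_c$ have disjoint supports by \eqref{eq:separated}. Hence $\|\Lambda B_t\gamma_t\|_2\ge1/49$.

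Together with Lemmas \ref{lem:recursion} and \ref{lem:holder}, this shows that Theorem \ref{thm:confine} applies, with a constant $C_0$ independent of $\eps$ and $L$. On the other hand, the bound on the slope of $P_s$ gives $|(\Lambda Z_t)_j|\le3\eps$. Since $|\cJ|\le801L$, we get $\|\Lambda Z_t\|_4\le20\eps$ for all $t$ and $\gamma$. This is a contradiction if $20\eps\le\delta_0$ and $L$ is large.
\end{proof}

\section{Nonexistence of local solutions and local immersions}\label{sec:geometry}

\subsection{Statement of the problem}

Let $\cP$ be the set of $f\in C^{0,1/2-}$ which are negative on $\overline\DD$. Let $\cM$ be the set of Riemannian metrics with coefficients in $C^{2,1/3-}$ and with $K<0$ on $\overline\DD$. Both are open subsets of Fr\'echet spaces, and so they are Baire spaces. We prove the following two statements, which contain Theorems \ref{thm:intro2} and \ref{thm:intro1}.

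\begin{thm}\label{thm:MA}
The set of $f\in\cP$ for which \eqref{eq:MA} has a $C^2$ solution on some nonempty open subset of $\DD$ is meagre in $\cP$.
\end{thm}

\begin{thm}\label{thm:metric}
The set of $g\in\cM$ for which \eqref{eq:isom} has a $C^2$ solution on some nonempty open subset of $\DD$ is meagre in $\cM$.
\end{thm}

The Gauss equation is classical also for $C^2$ immersions. We include the short proof, since we need the formula for $K$ which appears in it.

\begin{lem}\label{lem:gauss}
Let $g$ be a $C^2$ metric, and let $r$ be a $C^2$ solution of \eqref{eq:isom} with unit normal $\nu$. Put $h_{ij}=\nu\cdot\partial_{ij}r$. Then
\begin{equation}\label{eq:gaussformula}
\partial_{ij}r=\Gamma_{ij}^k\partial_kr+h_{ij}\nu,\qquad\det h=K\det g .
\end{equation}
\end{lem}

\begin{proof}
The first identity follows by differentiating \eqref{eq:isom} once. For a smooth map $r$ with induced metric $g$ one has
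\[
\partial_{11}r\cdot\partial_{22}r-|\partial_{12}r|^2=\partial_{12}g_{12}-\tfrac12\partial_{22}g_{11}-\tfrac12\partial_{11}g_{22}.
\]
By approximation this holds for $C^2$ maps in the sense of distributions. In our case both sides are continuous, so it holds pointwise. Insert the first identity of \eqref{eq:gaussformula} and compare with the standard formula
\begin{equation}\label{eq:K}
K\det g=\partial_{12}g_{12}-\tfrac12\partial_{22}g_{11}-\tfrac12\partial_{11}g_{22}+g_{kl}\big(\Gamma_{12}^k\Gamma_{12}^l-\Gamma_{11}^k\Gamma_{22}^l\big).\qedhere
\end{equation}
\end{proof}

From now on $\eps$ is the constant of Theorem \ref{thm:square}, and $G=G_\gamma$ is the function which that theorem provides for a given large $L$. We fix $\zeta\in C_c^\infty(\RR^2)$ equal to one on $[-1000,1000]^2$. Implicit constants may depend on the exponent $\alpha$ and on the objects $\cD$, $A$, $f_0$ and $g_0$ fixed below, but not on $L$.

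\subsection{The Monge--Amp\`ere equation}

\begin{proof}[Proof of Theorem \ref{thm:MA}]
Let $\cD\subset\DD$ be a disc with rational radius and rational centre $z_0$, and let $A\in GL_2(\mathbb Q)$. Denote by $\cE(\cD,A)$ the set of $f\in\cP$ for which \eqref{eq:MA} has a solution $u\in C^2(\cD)$ with
\[
|A^TD^2u\,A-H_0|\le\eps/10\qquad\text{on }\cD .
\]
A symmetric matrix with negative determinant is congruent to $H_0$. So every $f$ with a local $C^2$ solution belongs to one of these countably many sets. It suffices to show that each of them is nowhere dense.

Suppose that $\cE=\cE(\cD,A)$ is dense in a nonempty open set $\cU$, and choose a smooth $f_0\in\cU$. Define $\kappa>0$ by $\kappa^2=-f_0(z_0)(\det A)^2$. Since $f_0$ is a limit of elements of $\cE$, we have $|\kappa^2-1|\le\eps/4$. Put $A_1=\kappa^{-1/2}A$ and change variables by $z=z_0+A_1w$. This multiplies all right-hand sides by $(\det A_1)^2$. In the new variables $f_0(0)=-1$, and the solutions in the definition of $\cE$ satisfy $|D^2u-H_0|\le\eps/2$.

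Let $\mu=a^2/\log L$ and $\ell=\mu L$, so that $\ell\to0$ as $L\to\infty$. Set
\begin{equation}\label{eq:F}
F(w)=\zeta(w/\ell)\big(1+f_0(w)+2aG(w/\mu)\big).
\end{equation}
For every $\alpha<1/2$,
\[
\|F\|_{C^{0,\alpha}}\lesssim\ell^{1-\alpha}+a\mu^{-\alpha}\longrightarrow0 .
\]
Hence, for large $L$, the function $f=f_0-F$ lies in $\cU$, and the square $\mu\mathsf S_L$ lies in $\cD$. On this square $f=-1-2aG(\cdot/\mu)$.

Choose $\tilde f\in\cE$ with $|\tilde f-f|\le a^2$, and let $u$ be a corresponding solution. By \eqref{eq:N}, the function
\begin{equation}\label{eq:rescale}
v(x,y)=\mu^{-2}u(\mu x,\mu y)-xy
\end{equation}
satisfies \eqref{eq:model}. This contradicts Theorem \ref{thm:square}.
\end{proof}

\subsection{Isometric immersions}

For immersions we follow the same plan. On a square of side comparable to $\ell$, a height function solves \eqref{eq:MA} up to an error of order $\ell^2$. We need this error to be smaller than $a^2$, which is the reason for the exponent $1/3$.

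\begin{proof}[Proof of Theorem \ref{thm:metric}]
Let $\cE(\cD,A)$ now be the set of $g\in\cM$ which have a $C^2$ isometric immersion of $\cD$ with $|A^ThA-H_0|\le\eps/10$ on $\cD$. By Lemma \ref{lem:gauss}, these countably many sets cover the set in the theorem. Suppose that $\cE=\cE(\cD,A)$ is dense in a nonempty open set $\cU$, and choose a smooth metric $g_0\in\cU$.

Define $\kappa$ and $A_1$ as in the previous proof, with $K_{g_0}\det g_0$ as the right-hand side. Near $z_0$ we use the coordinates $w\mapsto\exp_{z_0}(A_1w)$, where $\exp$ is the exponential map of $g_0$. In these coordinates, let $f_0=K_{g_0}\det g_0$. Then
\[
f_0(0)=-1,\qquad|\partial g_0(w)|\lesssim|w| .
\]
The second fundamental form is a tensor, and the differential of the chart at $0$ is $A_1$. So there is a fixed neighbourhood of $0$ on which all the immersions in the definition of $\cE$ satisfy
\begin{equation}\label{eq:hclose}
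|h-H_0|\le2\eps/3 .
\end{equation}

This time take $\mu=a^3/\log L$, so that $\ell=\mu L=a/\log L$. Define $F$ by \eqref{eq:F}. Let $\psi$ be the Newtonian potential of $2F(\ell\,\cdot)$, so that $\Delta\psi=2F(\ell\,\cdot)$. Set
\[
\varphi(w)=\ell^2(\zeta\psi)(w/\ell),\qquad g=g_0+\varphi\,(\dd w_1^2+\dd w_2^2).
\]
For $0<\alpha<1/3$, the Schauder estimate for the Newtonian potential gives
\[
\|\zeta\psi\|_{C^{2,\alpha}}\lesssim\|F(\ell\,\cdot)\|_{C^{0,\alpha}}\lesssim\ell+aL^\alpha\lesssim1 .
\]
It follows that $|\partial\varphi|\lesssim\ell$, and that
\[
\|\varphi\|_{C^{2,\alpha}}\lesssim\ell^{1-\alpha}+a\mu^{-\alpha}\longrightarrow0 .
\]
Hence $g\in\cU$ for large $L$.

On the square $\mu\mathsf S_L$ we have $\Delta\varphi=2F$, and the Christoffel symbols of $g_0$ and $g$ are $O(\ell)$. So \eqref{eq:K} gives $K_g\det g=f_0-F+O(\ell^2)$ there. Choose $\tilde g\in\cE$ so close to $g$ in $C^2$ that, on this square,
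\begin{equation}\label{eq:gtilde}
|\Gamma_{ij}^k(\tilde g)|\lesssim\ell,\qquad K_{\tilde g}\det\tilde g=-1-2aG(\cdot/\mu)+O(\ell^2).
\end{equation}

Let $r$ be a corresponding immersion, with unit normal $\nu$, and consider the height function $u=\nu(0)\cdot r$. By \eqref{eq:hclose} and the Weingarten equations, $|\partial\nu|\lesssim1$. Thus $|\nu-\nu(0)|\lesssim\ell$ on the square, and
\[
\partial_ku=(\nu(0)-\nu)\cdot\partial_kr=O(\ell),\qquad1-\nu(0)\cdot\nu=\tfrac12|\nu-\nu(0)|^2=O(\ell^2).
\]
By \eqref{eq:gaussformula} and \eqref{eq:gtilde}, we conclude that
\[
D^2u=h+O(\ell^2),\qquad\det D^2u=-1-2aG(\cdot/\mu)+O(\ell^2)\qquad\text{on }\mu\mathsf S_L .
\]
Since $\ell^2=o(a^2)$, the function $v$ defined by \eqref{eq:rescale} satisfies \eqref{eq:model} when $L$ is large. This contradicts Theorem \ref{thm:square}.
\end{proof}

\section{Open problems and final remarks}\label{sec:open}

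We have shown that H\"older continuity of a strictly negative curvature does not guarantee a local $C^2$ isometric immersion. We have not determined the critical exponent. Our results say nothing about $\alpha\in[1/3,1)$ for \eqref{eq:isom}, or about $\alpha\in[1/2,1)$ for \eqref{eq:MA}.

The number $1/2$ is the natural limit of our construction. Bumps of size $\mu$ and height $\mu^\alpha$ need a length of order $\mu^{1-2\alpha}$ to build up a random walk of order one, and this length tends to zero only if $\alpha<1/2$. The further loss in Theorem \ref{thm:metric} comes from treating the terms of order $\ell^2$ as arbitrary errors. These terms vary slowly, and we expect that a more careful treatment gives $1/2$ for immersions as well. Whether local $C^2$ solutions always exist for $\alpha>1/2$ is a separate question, which would require a choice of Cauchy data adapted to the curvature.

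Finally, continuity of the second derivatives enters our proof through the smallness of $D^2v$ in \eqref{eq:model}. The argument therefore does not exclude immersions of class $C^{1,1}$, which are known to exist for special families of negatively curved metrics \cite{CS,Li}. It would be interesting to know whether every negatively curved $C^{2,\alpha}$ metric has a local immersion of that class.

\end{document}
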